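\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=magenta]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\AB}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\add}{\mathrm{add}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\inv}{inv}

\title[Solvable extensions with few ramified primes]{Constructing solvable extensions with few ramified primes}
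\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every number field $K$ and every finite solvable group $G$, we construct a tame extension of $K$ with Galois group $G$ in which at most $6\ell(G)$ primes ramify, where $\ell(G)\le\log_2|G|$ is the length of a chief series. Earlier logarithmic bounds for solvable groups required $|G|$ to be prime to the number of roots of unity in $K$, and so excluded all groups of even order. We prove the same bound for split embedding problems with solvable kernel.

The construction lifts Scholz extensions along a chief series while prescribing their arithmetic Chern--Simons invariants. Its arithmetic inputs are Poitou--Tate duality and the Chebotarev density theorem, and it gives a new proof of Shafarevich's theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Shafarevich \cite{Sha}, \cite[\S9.6]{NSW}, every finite solvable group $G$ is a Galois group over every number field $K$. The minimal ramification problem asks how many primes have to ramify in such an extension. For $K=\Q$, Boston and Markin \cite{BM} conjecture that the answer for $G\neq1$ is the rank of $G^{\mathrm{ab}}$, or $1$ if this rank is zero, the infinite place being counted. This is known for semiabelian nilpotent groups \cite{KNS}, but is open already for $p$-groups; see \cite{BSS} for an overview.

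The general upper bounds go back to an observation of Serre \cite[Chapter 2]{Serre}: for odd $p$, the method of Scholz and Reichardt realises a group of order $p^k$ over $\Q$ with at most $k$ ramified primes. This was extended and sharpened for nilpotent groups in \cite{GJ,Plans,MU}. Rabayev \cite{Rab} extracted the bound $3\log|G|$ for all groups of odd order from Neukirch's work \cite{Neu}. The most general result is due to Jarden and Ramiharimanana, and contains the following.

\begin{theorem}[\cite{JR}]\label{thm:JR}
Let $K$ be a number field and $G$ a finite solvable group whose order is prime to the number of roots of unity in $K$. Then $K$ has an extension with Galois group $G$ in which the number of ramified primes is at most the number of prime factors of $|G|$, counted with multiplicity.
\end{theorem}

The hypothesis on roots of unity fails for every group of even order. Without it, Scholz's method meets a reciprocity obstruction. Shafarevich avoids this obstruction by his shrinking procedure, which passes through groups much larger than $G$. By following that procedure, Schmid \cite{Schmid} bounded the number of ramified primes for a $2$-group over $\Q$ by a polynomial in its rank, the polynomial depending on its $2$-class. Recently Demeio \cite{Dem} solved the Grunwald problem for solvable groups, up to the Brauer--Manin obstruction, and reproved Shafarevich's theorem without shrinking. His main theorems do not bound the ramification, and we know of no explicit bound in the literature that covers all solvable groups.
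\smallskip

Our main result is a logarithmic bound with no hypothesis on $K$ or $|G|$. Write $\ell(G)$ for the length of a chief series of $G$, so that $\ell(G)\le\log_2|G|$.

\begin{theorem}\label{thm:main}
Let $K$ be a number field, $S$ a finite set of places of $K$ and $G$ a finite solvable group. Then there is a Galois extension of $K$ with group $G$ in which all places of $S$ split completely and at most $6\ell(G)$ places ramify. The ramification is tame, and all decomposition groups are cyclic.
\end{theorem}

As a function of $\ell(G)$ or of $|G|$, the bound is optimal up to the factor $6$, since $(\Z/2\Z)^k$ needs $k$ ramified places over $\Q$. It does not prove the conjecture of Boston and Markin. Where Theorem \ref{thm:JR} applies, it gives the better bound if the chief factors are small, and Theorem \ref{thm:main} does if they have large rank.

Theorem \ref{thm:main} is the case $L=K$ of the following statement about split embedding problems. A chief series of $G\rtimes\Gal(L/K)$ through $G$ always provides a series of the required kind.

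\begin{theorem}\label{thm:embedding}
Let $L/K$ be a finite Galois extension of number fields whose group acts on a finite group $G$. Let $1=G_0\subset\dots\subset G_l=G$ be normal subgroups of $G\rtimes\Gal(L/K)$ such that each $G_i/G_{i-1}$ is elementary abelian and is generated by one element as a $G\rtimes\Gal(L/K)$-module. Let $S$ be a finite set of places of $K$ containing the archimedean ones and those ramified in $L$.

Then there are a Galois extension $L'/K$ containing $L$ and an isomorphism $\Gal(L'/K)\simeq G\rtimes\Gal(L/K)$ over $\Gal(L/K)$, such that
\begin{enumerate}
\item all places of $L$ above $S$ split completely in $L'$;
\item at most $6l$ places outside $S$ ramify in $L'$. Each of them is tame, splits completely in $L$, and has decomposition group equal to its inertia group.
\end{enumerate}
\end{theorem}

The existence of $L'$, without (2), follows from \cite{Dem}. We use neither that result nor Shafarevich's theorem. Some examples are given in \S\ref{sec:illustrations}.
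\smallskip

Several ideas in the proof come from earlier work. The invariant that we control is a version of Kim's arithmetic Chern--Simons functional \cite{Kim}, which was applied to embedding problems in \cite{CKKPY}; see also \cite{CaSch}. Keeping track of a class in the third homology of a finite quotient is the point of view of Sawin and Wood \cite{SW}. The pigeonhole argument in \S\ref{sec:supply} is the one of Shafarevich and Neukirch \cite{Sha,Neu}. Demeio \cite{Dem} removes a cubic obstruction by choosing within a family prepared in advance, using a lemma of Smith, and \S\ref{sec:six} is a relative of that argument. What is new here is that the whole invariant can be prescribed with a bounded number of primes in each step.

\subsection*{Outline of the construction}
We work with homomorphisms $\varphi$ from the absolute Galois group of $K$ to groups $H\rtimes\Gamma$, where $H$ is finite and $\Gamma$ is the Galois group of a cyclotomic extension of $L$ over $K$. Scholz's local conditions guarantee that $\varphi$ lifts locally to any larger group. In \S\ref{sec:marked} we attach to such a $\varphi$ a functional $\CS_\varphi$ on a finite subgroup $\Omega(H)$ of the third cohomology of $H\rtimes\Gamma$ with coefficients in roots of unity. This functional governs the global obstruction to lifting.

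The inductive step is Theorem \ref{thm:six}. If $M$ is a chief factor and a Scholz homomorphism for $H/M$ has invariant zero, then it has a Scholz lift for $H$ with invariant zero and with at most six new ramified primes. The Hochschild--Serre filtration divides $\Omega(H)$ into parts which are linear, quadratic and cubic in $M$, and we treat them in this order.

In \S\ref{sec:one}, a single prime $q_0$ produces a lift with the right linear invariants, although Scholz's condition may fail at $q_0$. In \S\S\ref{sec:supply}--\ref{sec:three} we trade $q_0$ for three primes. Their mutual power residue symbols restore Scholz's condition and correct the quadratic invariants. The remaining error lies in the finite group $H_3(M)$, and we cannot predict it. In \S\ref{sec:six} we therefore prepare one lift for each possible error, together with one twisting cocycle. The cross terms are arranged so that, whatever the error of the cocycle, one of the prepared lifts cancels it. Only the three primes of that lift and the three primes of the cocycle ramify in the end.

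\section{Proof of Theorem \ref{thm:embedding}}

\subsection{Notation}
We fix the data of Theorem \ref{thm:embedding}, with $n=|G|>1$, and put $N=n^2$. We may enlarge $S$ so that it contains the primes dividing $n$. Let $\GG$ be the absolute Galois group of $K$. By $T$ we denote a finite set of places containing $S$, and by $\GG_T$ the largest quotient of $\GG$ unramified outside $T$. We choose a decomposition group $\GG_v\subset\GG$ at each place $v$. When a prime is supplied by Chebotarev's theorem, its decomposition group is chosen along with it.

Let $\mu$ be the group of roots of unity of order dividing a power of $n$, written additively, and fix an embedding of abstract groups $\iota:\mu\to\Q/\Z$. Put
\[
\Gamma=\Gal(L(\mu)/K),\qquad U=\Gal(L(\mu)/L(\mu_N)),\qquad V=U^N,
\]
and let $\gamma:\GG\to\Gamma$ be the natural map. The open normal subgroups $U$ and $V$ of $\Gamma$ are isomorphic to $\prod_{p\mid n}\Z_p$. In particular they have cohomological dimension $1$, and any group containing $V$ as an open subgroup has finite cohomology groups with finite coefficients.

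Cochains are inhomogeneous, continuous and normalised. A cochain \emph{vanishes on a subgroup} if it is zero whenever all its arguments lie in that subgroup. Inflation maps are often left out of the notation. For an abelian group $P$ we write $P^\vee=\Hom(P,\Q/\Z)$ and $P^*=\Hom(P,\mu)$, and $\Alt(P)$ for the group of alternating bilinear forms $P\times P\to\mu$. If $P$ is finite, killed by $N$, and acts trivially on $\mu$, then $H^2(P,\mu)\simeq\Alt(P)$, the class of $\tau$ corresponding to its \emph{commutator} $\tau(x,y)-\tau(y,x)$.

\subsection{Admissible primes}
A prime $v\notin S$ is \emph{admissible} if $\gamma(\GG_v)\subset V^N$. Then $\mu_N\subset K_v$, and $-1$ is an $N$-th power in $K_v$. The group $\GG_v^{\mathrm{ab}}/N\simeq(\Z/N\Z)^2$ has a basis consisting of a Frobenius lift $\Fr_v$ and an element $\sigma_v$ of inertia. The Hilbert symbol is perfect and alternating, so we can scale $\sigma_v$ such that
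\begin{equation}\label{eq:symbol}
\inv_v b(c\cup c')=\iota\big(b(c(\sigma_v),c'(\Fr_v))-b(c(\Fr_v),c'(\sigma_v))\big)
\end{equation}
for all homomorphisms $c,c'$ from $\GG_v$ to finite abelian groups $P,P'$ killed by $N$, and all bilinear $b:P\times P'\to\mu$.

\begin{lemma}\label{lem:local}
Let $P$ be a finite abelian group killed by $N$, and $\tau\in Z^2(P\times V,\mu)$ a cocycle with commutator $\alpha$ on $P$. For admissible $v$ and $c\in\Hom(\GG_v,P)$, we have
\[
\inv_v\,(c,\gamma)^*\tau=\iota\,\alpha(c(\sigma_v),c(\Fr_v)).
\]
\end{lemma}

\begin{proof}
Choose a bilinear form $b$ with commutator $\alpha$. The class of $\tau-b$ lies in the kernel of restriction to $P$. This kernel is $\Hom(V,P^*)$, and it dies on $P\times V^N$. Now apply \eqref{eq:symbol}.
\end{proof}

\subsection{Global duality}
Let $w\in Z^3(\GG_T,\mu)$, and suppose we are given cochains $t_v\in C^2(\GG_v,\mu)$ with $dt_v=w|_{\GG_v}$ for $v\in T$. The group $H^3(\GG_T,\mu)$ embeds into the product of the local groups at the real places \cite[I, Theorem 4.10]{Milne}, so $w=du$ for some $u\in C^2(\GG_T,\mu)$. We put
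\[
\int(w;t_v)=\sum_{v\in T}\inv_v(u|_{\GG_v}-t_v)\in\Q/\Z .
\]
By the reciprocity law, this is independent of $u$. If $q\notin T$ and $w$ vanishes on $\GG_q$, then adding $q$ to $T$ with $t_q=0$ does not change the value, because $H^2(\widehat\Z,\mu)=0$.

We use Poitou--Tate duality in the following form. It combines the nine-term exact sequence with the perfect pairing between the kernels of localisation in degrees $1$ and $2$, written in terms of cochains.

\begin{theorem}[{\cite[I, \S4]{Milne}, \cite[\S8.6]{NSW}}]\label{thm:PT}
Let $P$ be a finite $\GG_T$-module killed by $n$.
\begin{enumerate}
\item Let $w\in Z^2(\GG_T,P)$ and $f_v\in C^1(\GG_v,P)$ with $df_v=w|_{\GG_v}$ for $v\in T$. Suppose that $\int(w\cup z;f_v\cup z)=0$ for all $z\in Z^1(\GG_T,P^*)$. Then there is $f\in C^1(\GG_T,P)$ such that $df=w$ and $f|_{\GG_v}-f_v$ is a coboundary for all $v\in T$.
\item Every element of $H^2(\GG_T,P^*)^\vee$ has the form $\eta\mapsto\int(c\cup\eta;a_v\cup\eta)$, with $c\in Z^1(\GG_T,P)$ and $a_v\in P$ such that $c|_{\GG_v}=da_v$ for $v\in T$.
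\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:oneprime}
Let $P,w,f_v$ be as in the first sentence of Theorem \ref{thm:PT}(1), and let $x\in P$. Let $q\notin T$ be an admissible prime such that $\GG_q$ acts trivially on $P$, the cocycle $w$ vanishes on $\GG_q$, and
\[
\int(w\cup z;f_v\cup z)=\iota\langle x,z(\Fr_q)\rangle\qquad\text{for all }z\in Z^1(\GG_T,P^*).
\]
Then there is $f\in C^1(\GG_{T\cup\{q\}},P)$ such that $df=w$, $f(\sigma_q)=x$, and $f|_{\GG_v}-f_v$ is a coboundary for all $v\in T$.
\end{lemma}

\begin{proof}
Define $f_q\in\Hom(\GG_q,P)$ by $\sigma_q\mapsto x$ and $\Fr_q\mapsto0$. Consider $\int(w\cup z;f_v\cup z)$, taken over $T\cup\{q\}$, for $z\in Z^1(\GG_{T\cup\{q\}},P^*)$. By \eqref{eq:symbol} and the hypothesis, it vanishes if $z$ is unramified at $q$. Hence it equals $\iota\langle y,z(\sigma_q)\rangle$ for some $y\in P$. After redefining $f_q(\Fr_q)=-y$ it vanishes for all $z$, and Theorem \ref{thm:PT}(1) applies.
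\end{proof}

\subsection{Marked homomorphisms and their invariants}\label{sec:marked}
A \emph{$\Gamma$-group} is a finite group $H$, of order dividing a power of $n$, with an action of $\Gamma/V$. We write $E=H\rtimes\Gamma$, and all homomorphisms from $\GG$ or $\GG_v$ to $E$ are assumed to lift $\gamma$. Put
\[
\Omega(H)=\ker\big(H^3(E,\mu)\to H^3(\Gamma,\mu)\big).
\]
This group is finite, being filtered by subquotients of the groups $H^i(\Gamma,H^j(H,\mu))$ with $j\ge1$. As $\Gamma$ is a retract of $E$, it can be computed with cochains that vanish on $\Gamma$. Its dual $\Omega(H)^\vee$ is covariant in $H$.

For $\psi:\GG_v\to E$ and $a\in H$, put $\psi'=a\psi a^{-1}$. For $\omega\in Z^3(E,\mu)$, the standard homotopy attached to conjugation gives the cochain
\[
(D_a\omega)(\sigma,\sigma')=\omega(a,\psi\sigma,\psi\sigma')-\omega(\psi'\sigma,a,\psi\sigma')+\omega(\psi'\sigma,\psi'\sigma',a),
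\]
with $dD_a\omega=\psi^*\omega-\psi'^*\omega$. Modulo coboundaries, $D_a(d\tau)$ equals $\psi^*\tau-\psi'^*\tau$, and the homotopies of two successive conjugations add up to that of their composite.

A \emph{marking} of $\psi:\GG_v\to E$ is the following datum.
\begin{itemize}
\item If $v\in S$, it is an element $g_v\in H$ with $g_v\psi g_v^{-1}=\gamma$.
\item If $v$ is admissible, it is a character $\theta_v:\GG_v\to\Z/N\Z$ with $\theta_v(\sigma_v)=1$, together with $x_v\in H$ such that $x_v^n=1$ and $\psi(\sigma)=x_v^{\theta_v(\sigma)}\gamma(\sigma)$.
\end{itemize}
The second case is Scholz's condition.

Let $\omega\in Z^3(E,\mu)$ vanish on $\Gamma$. A marking determines a cochain $t_v(\omega)$ with $dt_v(\omega)=\psi^*\omega$. For $v\in S$ we take $D_{g_v}\omega$. For admissible $v$, factor $\psi$ as
\[
\GG_v\xrightarrow{(\theta_v,\gamma)}\Z/N\Z\times V\longrightarrow E,\qquad (i,g)\mapsto x_v^ig.
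\]
The group $H^3(\Z/N\Z\times V,\mu)$ embeds into $H^3(\Z/N\Z,\mu)$, since $H^2(\Z/N\Z,\mu)=0$. Inflation from $H^3(\Z/n\Z,\mu)$ to $H^3(\Z/n^2\Z,\mu)$ is zero. So the pull-back of $\omega$ to $\Z/N\Z\times V$ is a coboundary $dt$, and we let $t_v(\omega)$ be the pull-back of $t$.

Write $\equiv$ for equality up to a cocycle of local invariant zero. By Lemma \ref{lem:local}, $t_v(\omega)$ is well defined up to $\equiv$. The following properties are immediate from the definitions.
\begin{enumerate}
\item[(T1)] The cochain $t_v(\omega)$ is additive in $\omega$ and compatible with homomorphisms of $\Gamma$-groups.
\item[(T2)] If $\tau\in C^2(E,\mu)$ vanishes on $\Gamma$, then $t_v(d\tau)\equiv\psi^*\tau$.
\item[(T3)] For $a\in H$, mark $a^{-1}\psi a$ by $g_va$ or by $(\theta_v,a^{-1}x_va)$. This replaces $t_v(\omega)$ by $t_v(\omega)+D_a\omega$, where $D_a$ is formed for $a^{-1}\psi a$.
\end{enumerate}

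Now let $P\subset H$ be an abelian subgroup, killed by $n$ and normal in $E$. Let $Z(H,P)$ be the group of $\omega\in Z^3(E,\mu)$ that vanish on $\Gamma$ and on $P\times V$.

\begin{definition}
A \emph{marked homomorphism} is a homomorphism $\varphi:\GG\to E$ together with a set $T$, a marking at each $v\in T$, and a finite set $Q$ of admissible primes outside $T$, such that $\varphi$ is unramified outside $T\cup Q$ and $\varphi(\GG_q)\subset P\times V$ for $q\in Q$. Its \emph{invariant} is
\[
\CS_\varphi:Z(H,P)\to\Q/\Z,\qquad \CS_\varphi(\omega)=\int(\varphi^*\omega;t_v),
\]
where $t_v=t_v(\omega)$ for $v\in T$ and $t_q=0$ for $q\in Q$. If $Q$ is empty, we call $\varphi$ a \emph{Scholz homomorphism}.
\end{definition}

For $q\in Q$ we write simply $\varphi(\sigma_q)$ and $\varphi(\Fr_q)$ for the $P$-components of these elements. Suppose that $\tau$ vanishes on $\Gamma$ and $d\tau\in Z(H,P)$, and let $\alpha$ be the commutator of $\tau$ on $P$. By (T2) and Lemma \ref{lem:local},
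\begin{equation}\label{eq:coboundary}
\CS_\varphi(d\tau)=\sum_{q\in Q}\iota\,\alpha(\varphi(\sigma_q),\varphi(\Fr_q)).
\end{equation}
Taking $P=1$, we see that the invariant of a Scholz homomorphism is an element of $\Omega(H)^\vee$. By (T1), invariants are compatible with homomorphisms of pairs $(H,P)$.

The following changes do not affect $\CS_\varphi$ on $Z(H,P)$. Unramified primes may be added to or removed from $Q$, subject to the condition in the definition. A prime $v\in T\smallsetminus S$ with $x_v=1$ may be removed from $T$. Finally, if $q\in Q$ and $\varphi(\Fr_q)$ is a multiple of $\varphi(\sigma_q)$, then $q$ may be moved to $T$, with $x_q=\varphi(\sigma_q)$ and a suitable $\theta_q$.

\subsection{Linear cocycles}\label{sec:linear}
Put $\bar E=E/P$. Choose a set-theoretic section of $H\to H/P$ that respects the identity, and extend it to a section $s:\bar E\to E$ by $s(hg)=s(h)g$ for $g\in\Gamma$. Define $\nu\in C^1(E,P)$ by $g=\nu(g)s(\bar g)$. Then $d\nu=-e$, where $e\in Z^2(\bar E,P)$ is the cocycle of the extension. Both $\nu$ and $e$ vanish on $\Gamma$.

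Let $\Fil^j$ be the complex of cochains on $E$ with values in $\mu$ that depend on their last $j$ arguments only through their images in $\bar E$. The cocycle identity shows that every $3$-cocycle in $\Fil^2$ has the form
\begin{equation}\label{eq:linear}
\omega=\nu\cup\eta+\omega_0,\qquad \eta\in Z^2(\bar E,P^*),\quad\omega_0\in C^3(\bar E,\mu),
\end{equation}
where $\langle x,\eta(g,h)\rangle=\omega(x,g,h)$ for $x\in P$. We call $\omega$ \emph{linear} if it lies in $\Fil^2$ and in $Z(H,P)$. The second condition means that $\omega_0$ vanishes on $\Gamma$ and $\eta$ vanishes on $V$. We write $\delta$ for the coboundary of $\bar E$ with values in bilinear forms.

\begin{lemma}\label{lem:HS}
To each $\omega\in Z(H,P)$ one can attach $\xi_\omega\in Z^1(\bar E,\Alt(P))$, with the following properties.
\begin{enumerate}
\item The map $\omega\mapsto\xi_\omega$ is additive and kills linear cocycles. It commutes with pull-back along homomorphisms of pairs $(H,P)$ that induce the identity on $\bar E$.
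\item If $\xi_\omega=\delta\alpha$ with $\alpha\in\Alt(P)$, then there is $\tau\in C^2(E,\mu)$, vanishing on $\Gamma$, such that $\omega-d\tau$ is linear and $\tau$ has commutator $\alpha$ on $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Hochschild and Serre \cite[Chapter II]{HS}, applied to finite quotients of $E$, we have
\[
H^{i+j}(\Fil^j/\Fil^{j+1})\simeq C^j(\bar E,H^i(P,\mu)).
\]
The first differential is the coboundary of $\bar E$, after normalising signs, and for $j=0$ the isomorphism is restriction to $P$. Hence the inclusion of $\Fil^1$ into the complex of all cochains vanishing on $P$ is a quasi-isomorphism. So $\omega$ defines a class in $H^3(\Fil^1)$. Let $\xi_\omega$ be its image in $H^3(\Fil^1/\Fil^2)=C^1(\bar E,\Alt(P))$. This is a cocycle, and (1) is clear.

For (2), extend a cocycle on $P$ with commutator $\alpha$ to a cochain $\tau$ on $E$. The class of $\omega-d\tau$ in $H^3(\Fil^1)$ then comes from $H^3(\Fil^2)$. After changing $\tau$ by a cochain vanishing on $P$, we have $\omega-d\tau\in\Fil^2$. Subtracting the inflation of $\tau|_\Gamma$, we may assume that $\tau$ vanishes on $\Gamma$. Write $\omega-d\tau$ as in \eqref{eq:linear}. Since $H^2(V,P^*)=0$, there is $z\in C^1(\bar E,P^*)$ such that $\eta-dz$ vanishes on $V$. Replace $\tau$ by $\tau-\nu\cup z$.
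\end{proof}

Let $\varphi$ be a marked homomorphism. A \emph{rigid cocycle} is a cocycle $c\in Z^1(\GG_{T\cup Q},P)$, where $\GG$ acts through $\varphi$, together with elements $a_v\in P$ such that $c|_{\GG_v}=da_v$ for $v\in T$. The twist $c\varphi$ restricts to $a_v^{-1}\varphi a_v$ on $\GG_v$, so it is marked as in (T3). For linear $\omega$, the formula defining $D_a$ gives $D_{a}\omega=a\cup\eta$ for $a\in P$. Hence
\begin{equation}\label{eq:twist}
\CS_{c\varphi}(\omega)-\CS_\varphi(\omega)=\int(c\cup\eta;a_v\cup\eta)\qquad(\omega\text{ linear}),
\end{equation}
where the local cochains at $Q$ are zero.

\subsection{Lifting with one prime}\label{sec:one}
From here until the end of \S\ref{sec:six}, we consider the following situation.
\begin{equation}\label{eq:setup}
\parbox{0.84\textwidth}{$H$ is a $\Gamma$-group of exponent dividing $n$ on which $U$ acts trivially. $M\subset H$ is an elementary abelian $p$-group, normal in $E$ and generated as an $\bar E$-module by $m\ne0$, where $\bar E=E/M$. We are given a surjective Scholz homomorphism $\bar\varphi:\GG\to\bar E$, marked at $T$, and $\lambda\in\Omega(H)^\vee$ whose image in $\Omega(H/M)^\vee$ is $\CS_{\bar\varphi}$.}
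\end{equation}
For each $v\in T$ we choose a lift to $H$ of the element $g_v$ or $x_v$ in the marking of $\bar\varphi$, keeping $\theta_v$. This defines a marked $\varphi_v:\GG_v\to E$. A \emph{lift} of $\bar\varphi$ is a marked homomorphism to $E$ that induces $\bar\varphi$ and whose marked restriction to $\GG_v$ is conjugate to $\varphi_v$ by an element of $M$, for all $v\in T$. We use the notation of \S\ref{sec:linear} with $P=M$.

Put $\VV=\bar\varphi^{-1}(V)$. For $T'\supset T$, let $\AB_{T'}$ be the largest abelian quotient of $\VV$ that is killed by $N$ and unramified outside $T'$. It is finite, and has $V/V^N$ as a quotient.

\begin{proposition}\label{prop:one}
There are a prime $q_0$ and a lift $\varphi_0$ of $\bar\varphi$, with $Q=\{q_0\}$, such that $\varphi_0(\sigma_{q_0})=m$ and $\CS_{\varphi_0}(\omega)=\lambda(\omega)$ for all linear $\omega$.
\end{proposition}

\begin{proof}
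Put $f_v=\nu\circ\varphi_v$, so that $df_v=-e$. Let $Y$ be the group of pairs $(\omega,z)$, where $\omega=\nu\cup\eta+\omega_0$ is linear and $z\in C^1(\GG_T,M^*)$ satisfies $dz=\bar\varphi^*\eta$. For any local or global cochain $f$ with $df=-e$, the homomorphism $f\cdot s\bar\varphi$ pulls $\omega$ back to
\begin{equation}\label{eq:pullback}
f\cup\eta+\omega_0=(\omega_0-e\cup z)-d(f\cup z).
\end{equation}
We can therefore define a homomorphism $\Lambda:Y\to\Q/\Z$ by
\[
\Lambda(\omega,z)=\int\big(\omega_0-e\cup z;\ t_v(\omega)+f_v\cup z\big).
\]

Let $\NN\subset\GG_T$ be the kernel of $\bar\varphi$. The restriction of $z$ to $\NN$ is an $\bar E$-equivariant homomorphism. If it is zero, then $z$ is inflated from $\bar E$. In that case $\bar\omega=\omega_0-e\cup z$ is a cocycle on $\bar E$ that vanishes on $\Gamma$ and inflates to $\omega+d(\nu\cup z)$. By (T1) and (T2), we then have $\Lambda(\omega,z)=\CS_{\bar\varphi}(\bar\omega)=\lambda(\omega)$.

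Thus $\Lambda(\omega,z)-\lambda(\omega)$ depends only on $z|_\NN\in\Hom_{\bar E}(\NN,M^*)$. The latter group is finite, as $H^1(\GG_T,M^*)$ and $H^2(\bar E,M^*)$ are. The functionals $z\mapsto\iota\langle m,z(r)\rangle$ with $r\in\NN$ form a subgroup of its dual. They have no common zero other than $0$, because $m$ generates $M$, so they fill the dual. Hence there is $r\in\NN$ with
\[
\Lambda(\omega,z)-\lambda(\omega)=\iota\langle m,z(r)\rangle\qquad\text{for all }(\omega,z)\in Y.
\]

By Chebotarev's theorem, choose $q_0\notin T$ such that $\GG_{q_0}\subset\VV$ and $\Fr_{q_0}$ has the same image as $r$ in $\AB_T$. This prime is admissible. Since $\eta$ vanishes on $V$, each $z$ is a homomorphism on $\VV$, so $z(\Fr_{q_0})=z(r)$. The pairs $(0,z)$ show that Lemma \ref{lem:oneprime} applies with $w=-e$ and $x=m$. We obtain $f$ with $df=-e$, $f(\sigma_{q_0})=m$ and $f|_{\GG_v}=f_v+da_v$ for $v\in T$. It defines a lift $\varphi=f\cdot s\bar\varphi$.

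Let $(\omega,z)\in Y$, and choose $u$ on $\GG_T$ with $du=\omega_0-e\cup z$. By \eqref{eq:pullback}, we can compute $\CS_\varphi(\omega)$ with the cochain $u-f\cup z$. At $v\in T$, the local cochain of $\varphi$ is $t_v(\omega)+a_v\cup\eta$ by (T3), so the local term differs from that of $\Lambda$ by the coboundary $d(a_v\cup z)$. At $q_0$, the cochain $u$ contributes nothing, and \eqref{eq:symbol} evaluates $f\cup z$. Therefore
\[
\CS_\varphi(\omega)=\Lambda(\omega,z)-\iota\langle m,z(\Fr_{q_0})\rangle=\lambda(\omega).
\]
It follows that, for linear $\omega$, the difference $\CS_\varphi(\omega)-\lambda(\omega)$ depends only on the class of $\bar\varphi^*\eta$ in $H^2(\GG_T,M^*)$. By Theorem \ref{thm:PT}(2) and \eqref{eq:twist}, a twist by a rigid cocycle unramified outside $T$ makes this difference zero.
\end{proof}

We fix $q_0$ and $\varphi_0$, and put $T_0=T\cup\{q_0\}$.

\subsection{Twisting by free modules}\label{sec:free}
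Put $\Delta=\bar E/V$ and $R=\F_p[\Delta]$. Let $\pi:R\to M$ be the map $y\mapsto ym$, and $I$ its kernel. Let $\kappa:\Delta\to\F_p^\times$ describe the action on $\mu_p$, and define a linear involution of $R$ by $g^\dagger=\kappa(g)g^{-1}$. An invariant bilinear form $b:R\times R\to\mu_p$ is determined by the linear form $b(1,\cdot)$, which is arbitrary, and it satisfies
\begin{equation}\label{eq:dagger}
b(y,1)=b(1,y^\dagger).
\end{equation}
We call $y\in R$ \emph{even} if $y\in B+B^\dagger+\F_p$ for some $B\in R$. The even elements form a subgroup, and are fixed by $\dagger$.

\begin{lemma}\label{lem:even}
Let $(P,x_0)$ be $(M,m)$ or $(R,1)$. If $x\in P$ satisfies $\alpha(x_0,x)=0$ for all invariant $\alpha\in\Alt(P)$, then $x=yx_0$ with $y$ even.
\end{lemma}

\begin{proof}
Otherwise there is a linear form $\chi:P\to\mu_p$ that kills all such $yx_0$, but not $x$. Let $\alpha$ be the invariant bilinear form on $R$ with $\alpha(1,y)=\chi(yx_0)$. Then $\alpha(1,1)=0$, and $\alpha(y,1)=-\alpha(1,y)$ by \eqref{eq:dagger}. By invariance, $\alpha$ is alternating. Also by invariance, it vanishes when its second argument lies in the left ideal annihilating $x_0$. So it descends to $P$, and $\alpha(x_0,x)\neq0$, a contradiction.
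\end{proof}

For invariant $\alpha\in\Alt(M)$, Lemma \ref{lem:HS} with $\omega=0$ gives a linear cocycle $d\tau$ such that $\tau$ has commutator $\alpha$. As $\CS_{\varphi_0}(d\tau)=\lambda(d\tau)=0$, formula \eqref{eq:coboundary} gives $\alpha(m,\varphi_0(\Fr_{q_0}))=0$. Hence
\[
\varphi_0(\Fr_{q_0})=y_0m\qquad\text{with $y_0$ even.}
\]

Next consider the $\Gamma$-group $R^k\rtimes H$ with its subgroup $P=R^k\times M$. The corresponding quotient is again $\bar E$. Enlarge the set $Q$ of $\varphi_0$ by finitely many admissible primes $q$ with $\GG_q\subset\VV$. A rigid cocycle $c$ with values in $R^k$ then gives a marked homomorphism $(c,\varphi_0):\GG\to R^k\rtimes E$, the twist of $(0,\varphi_0)$ by $c$.

\begin{lemma}\label{lem:free}
Let $\omega\in Z(R^k\rtimes H,P)$, and suppose that $\xi_\omega=\delta\alpha$ for a form $\alpha\in\Alt(R^k)$, pulled back to $P$. Then
\[
\CS_{(c,\varphi_0)}(\omega)-\CS_{(0,\varphi_0)}(\omega)=\sum_{q\in Q}\iota\,\alpha(c(\sigma_q),c(\Fr_q)).
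\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:HS} and \eqref{eq:coboundary}, it suffices to show that the left-hand side is zero for linear $\omega$. It is then given by \eqref{eq:twist}, which involves only the component $\eta'$ of $\eta$ in $(R^k)^*$. Shapiro's lemma gives $H^2(\bar E,R^*)=H^2(V,\mu_p)=0$, so $\eta'=dz$. We compute \eqref{eq:twist} with $u=-c\cup z$. At $v\in T$, the local term is the coboundary $-d(a_v\cup z)$. At $q\in Q$ it is zero, since $z$ is a homomorphism on $V$ and so vanishes on $V^N$.
\end{proof}

\subsection{A supply of primes}\label{sec:supply}
Let $q\notin T_0$ be a prime such that $\GG_q\subset\VV$ and $\Fr_q$ has the same image as $\Fr_{q_0}$ in $\AB_{T_0}$. Then $q$ is admissible, and $\varphi_0(\Fr_q)=y_0m$. We claim that there is a rigid cocycle $c\in Z^1(\GG_{T_0\cup\{q\}},R)$ with
\begin{equation}\label{eq:candidate}
c(\sigma_{q_0})=-1,\qquad c(\Fr_{q_0})=0,\qquad c(\sigma_q)=1.
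\end{equation}
Indeed, apply Lemma \ref{lem:oneprime} to $T_0$, with $w=0$, $x=1$, $f_v=0$ for $v\in T$, and $f_{q_0}$ given by the first two equations. By \eqref{eq:symbol}, its hypothesis reads $\langle1,z(\Fr_{q_0})\rangle=\langle1,z(\Fr_q)\rangle$, which holds by the choice of $q$.

We call such a pair $(q,c)$ a \emph{candidate}, and $c(\Fr_q)\in R$ its \emph{spin}. We have no control over the spin, apart from the following.

\begin{lemma}\label{lem:reciprocity}
The spin of a candidate is even. If $(q,c)$ and $(q',c')$ are candidates with $q\ne q'$, then $c'(\Fr_q)=c(\Fr_{q'})^\dagger$.
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:free} with $\omega=0$ and $\alpha$ invariant. By \eqref{eq:candidate}, the term at $q_0$ is zero. With $k=1$, we get $\alpha(1,c(\Fr_q))=0$ for all invariant $\alpha\in\Alt(R)$, and Lemma \ref{lem:even} applies. With $k=2$ and $\alpha(x,x')=b(x_1,x_2')-b(x_1',x_2)$, we get $b(1,c'(\Fr_q))=b(c(\Fr_{q'}),1)$ for all invariant bilinear $b$. Now use \eqref{eq:dagger}.
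\end{proof}

\begin{lemma}\label{lem:pigeonhole}
Colour the candidates with finitely many colours. Let $k\ge1$, and suppose that for each colour $C$ we are given elements $y_{ij}(C)\in R$, for $1\le i<j\le k$. Then there are candidates $(q_1,c_1),\dots,(q_k,c_k)$ with distinct primes and a common colour $C$, such that $c_j(\Fr_{q_i})=y_{ij}(C)$ for all $i<j$.
\end{lemma}

\begin{proof}
We choose candidates one after another. The cocycles of $h$ candidates with distinct primes are homomorphisms on $\VV$, and together with the projection they give a map $\VV\to\AB_{T_0}\times R^h$. This map is surjective: the conjugates of the inertia element at the $i$-th prime generate the $i$-th factor $R$, and are trivial in the other factors. By Chebotarev's theorem, we can therefore choose the next candidate $(q,c)$ with arbitrary values of all previous cocycles at $\Fr_q$.

Suppose that no colour has yet occurred $k$ times. If a previous candidate $(q',c')$ is the $i$-th of colour $C$, and $C$ has occurred $j-1$ times so far, we require $c'(\Fr_q)=y_{ij}(C)^\dagger$. Eventually some colour occurs $k$ times. By Lemma \ref{lem:reciprocity}, the candidates of that colour are as required.
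\end{proof}

\subsection{Lifting with three primes}\label{sec:three}
For an abelian subgroup $P\subset H$, put $H_3(P)=H^3(P,\mu)^\vee$. An element $a\in H_3(P)$ defines $[a]\in\Omega(H)^\vee$ by $[a](\omega)=a(\omega|_P)$. This construction commutes with homomorphisms.

\begin{proposition}\label{prop:three}
In the situation \eqref{eq:setup}, $\bar\varphi$ has a surjective Scholz lift $\varphi$, marked at $T$ and at three further primes $q_1,q_2,q_3$ with $x_{q_i}=\pm m$, such that $\CS_\varphi=\lambda+[a]$ for some $a\in H_3(M)$.
\end{proposition}

\begin{proof}
It suffices to achieve $\CS_\varphi=\lambda$ on the classes of $\Omega(H)$ that restrict to zero on $M$. The kernel of restriction from $H^3(M\times U,\mu)$ to $H^3(M,\mu)$ is $\Hom(U,\Alt(M))$, which dies on $M\times V$. So a cocycle in such a class, vanishing on $\Gamma$, restricts to a coboundary $dt$ on $M\times V$, and we may take $t$ to vanish on $V$. Extending $t$ by zero and subtracting $dt$, we obtain a representative in $Z(H,M)$. Fix a finite set $\mathcal Z\subset Z(H,M)$ representing all these classes.
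\smallskip

\emph{Step 1: the effect of three candidates.}
Put $(\epsilon_1,\epsilon_2,\epsilon_3)=(1,1,-1)$. Let $(q_i,c_i)$, for $i=1,2,3$, be candidates with distinct primes and the same spin $y_1$. For $i\ne j$, put $z_{ij}=\epsilon_i\epsilon_jc_j(\Fr_{q_i})$, so that $z_{ji}=z_{ij}^\dagger$. Consider the lift
\[
\varphi=\pi(\epsilon_1c_1+\epsilon_2c_2+\epsilon_3c_3)\,\varphi_0 .
\]
It is unramified at $q_0$, since $\sum\epsilon_i=1$. At $q_i$ we have
\begin{equation}\label{eq:rows}
\varphi(\sigma_{q_i})=\epsilon_im,\qquad\varphi(\Fr_{q_i})=\epsilon_i\rho_im,\qquad\text{where }\rho_i=d_i+\sum_{j\ne i}z_{ij}
\end{equation}
and $d_i=\epsilon_iy_0+y_1$ is even. The image of $\varphi$ contains $m$ and maps onto $\bar E$, so $\varphi$ is surjective. If all $\rho_i$ lie in $I+\F_p$, then we can drop $q_0$ and mark $q_1,q_2,q_3$, and $\varphi$ becomes a Scholz homomorphism.

Let $\omega\in Z(H,M)$. The restriction of $\xi_\omega$ to $U$ is a homomorphism, so $\xi_\omega$ is inflated from $\Delta$. The module of bilinear forms on $R$ is cohomologically trivial for $\Delta$, so $\pi^*\xi_\omega=\delta b$ for some bilinear $b:R\times R\to\mu_p$. Put
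\[
\beta_\omega(y)=b(1,y)-b(y^\dagger,1).
\]
By \eqref{eq:dagger} this does not depend on the choice of $b$, and so it is additive in $\omega$. For a rigid cocycle $c$ with values in $R$, write $F_\omega(c)=\CS_{\pi(c)\varphi_0}(\omega)$. We claim that
\begin{equation}\label{eq:quadratic}
\CS_\varphi(\omega)=\sum_iF_\omega(\epsilon_ic_i)-2F_\omega(0)+\sum_{i<j}\iota\,\beta_\omega(z_{ij}).
\end{equation}

Let $p_\Sigma,p_i,p_0:R^3\rtimes E\to E$ send $(x,g)$ to $\pi(x_1+x_2+x_3)g$, to $\pi(x_i)g$ and to $g$, respectively. Put $\omega'=p_\Sigma^*\omega-\sum_{i=1}^3p_i^*\omega+2p_0^*\omega$. By Lemma \ref{lem:HS}(1), the form $\xi_{\omega'}$ does not involve the $M$-coordinate, and equals $\sum_{i\ne j}\xi_\omega(\pi x_i,\pi x_j')$. This is $\delta\alpha$ for
\[
\alpha(x,x')=\sum_{i<j}\big(b(x_i,x_j')-b(x_i',x_j)\big).
\]
Apply Lemma \ref{lem:free} to $\omega'$ and $c=(\epsilon_ic_i)_i$. We have $\CS_{(0,\varphi_0)}(\omega')=0$, and the term at $q_0$ is zero. Each pair $i<j$ contributes $b(1,z_{ij})$ at $q_i$ and $-b(z_{ji},1)$ at $q_j$. This proves \eqref{eq:quadratic}.
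\smallskip

\emph{Step 2: a family of Scholz lifts.}
Colour a candidate by its spin and by the values $F_\omega(\pm c)$ for $\omega\in\mathcal Z$. Each $\omega$ is killed by some integer, so there are finitely many colours. For each colour, choose $B_0\in R$ with $d_1-d_2-d_3\in B_0+B_0^\dagger+\F_p$, which is possible because the $d_i$ are even. Put
\[
\BB=\{B\in R: B+B^\dagger\in I+\F_p\}.
\]
Lemma \ref{lem:pigeonhole}, with $k=3|\BB|$, provides candidates of one colour that form one triple for each $B\in\BB$, with
\[
z_{12}=-d_2-(B_0+B),\qquad z_{13}=-d_3-(B_0+B)^\dagger,\qquad z_{23}=(B_0+B)^\dagger .
\]
In \eqref{eq:rows} we then have $\rho_2=\rho_3=0$ and $\rho_1\in I+\F_p$. So each triple gives a surjective Scholz lift $\psi_B$. By \eqref{eq:quadratic},
\begin{equation}\label{eq:family}
\CS_{\psi_B}(\omega)=\CS_{\psi_0}(\omega)-\iota\,\beta_\omega(B)\qquad\text{for }\omega\in\mathcal Z.
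\end{equation}

\emph{Step 3: choosing $B$.}
Suppose that $\omega\in Z(H,M)$ and that $\beta_\omega$ vanishes on $\BB$. We show that $\CS_{\psi_0}(\omega)=\lambda(\omega)$.

By the definition of $\BB$, there is a linear form $\chi:R\to\mu_p$ that vanishes on $I+\F_p$ and satisfies $\chi(y+y^\dagger)=\beta_\omega(y)$. Change $b$ by an invariant form so that $b(1,y)=\chi(y)$ for all $y$. Then $b(y^\dagger,1)=\chi(y)-\beta_\omega(y)=-\chi(y^\dagger)$, so that
\[
b(y,1)=-b(1,y),\qquad b(1,1)=0,\qquad b(1,I)=0.
\]
The values of $\delta b$ are alternating forms that vanish on $R\times I$. Hence the functions $b(x,y)+b(y,x)$ and $b(x,x)$, and the restriction of $b$ to $R\times I$, are invariant. It follows that $b$ is alternating and vanishes on $R\times I$. So it descends to $\alpha\in\Alt(M)$ with $\xi_\omega=\delta\alpha$.

By Lemma \ref{lem:HS}, the class of $\omega$ in $\Omega(H)$ contains a linear cocycle $\omega_1$. Lemma \ref{lem:free} with $\alpha=0$, applied to the pull-back of $\omega_1$ to $R\rtimes E$, shows that twisting $\varphi_0$ by $\pi(c)$ does not change its value on $\omega_1$. As $\psi_0$ is a Scholz homomorphism, we obtain
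\[
\CS_{\psi_0}(\omega)=\CS_{\psi_0}(\omega_1)=\CS_{\varphi_0}(\omega_1)=\lambda(\omega).
\]

Thus $\CS_{\psi_0}-\lambda$ vanishes on the kernel of the homomorphism $Z(H,M)\to\BB^\vee$, $\omega\mapsto\iota\beta_\omega|_\BB$. By duality for finite abelian groups, it equals $\omega\mapsto\iota\beta_\omega(B)$ for some $B\in\BB$. By \eqref{eq:family}, the lift $\psi_B$ has the required property.
\end{proof}

\subsection{Lifting with six primes}\label{sec:six}
It remains to remove the error $[a]$. Let $W\subset H_3(M\times M)$ be the intersection of the kernels of the maps induced by the two projections, and let $\add:M\times M\to M$ be the addition. If $p$ is odd, put $J=0$. If $p=2$, let $J\subset\Omega(H)^\vee$ be the subgroup generated by $\omega\mapsto\iota\,\omega(m,m,m)$. This functional has order at most $2$, and it vanishes on a class exactly when that class is trivial on $\langle m\rangle$.

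\begin{lemma}\label{lem:cross}
For each $a\in H_3(M)$ there is $u\in W$ with $[a+\add_*u]\in J$.
\end{lemma}

\begin{proof}
By duality, we must show that a class $\omega\in\Omega(H)$ killed by $J$ and by $[\add_*W]$ is trivial on $M$. The second condition says that $\add^*(\omega|_M)$ is a sum of classes pulled back from the two factors, that is, $\omega|_M$ is primitive. The group $H^3(M,\mu)\simeq H^4(M,\Z)$ is killed by $p$, so it embeds naturally into the Hopf algebra $H^*(M,\F_p)$, in degree $4$.

For odd $p$, the primitive elements of this algebra lie in degrees $1$ and $2p^j$, so $\omega|_M=0$. For $p=2$, the primitive elements of degree $4$ are the powers $\chi^4$ with $\chi\in\Hom(M,\F_2)$. Since $\omega|_M$ is invariant under $E$, so is $\chi$. The first condition gives $\chi(m)=0$, and hence $\chi=0$.
\end{proof}

\begin{lemma}\label{lem:framing}
Let $\varphi:\GG\to E$ be a Scholz homomorphism with $x_q=\pm m$ at some marked prime $q$. By changing only $\theta_q$, we can add any element of $J$ to $\CS_\varphi$.
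\end{lemma}

\begin{proof}
We may assume that $p=2$. Let $\theta_0:\GG_q\to\Z/N\Z$ be the unramified character with $\theta_0(\Fr_q)=1$. Then $(\theta_q+2\theta_0,m)$ is another marking. Let $t$ be the cochain on $\Z/N\Z\times V$ used to define $t_q(\omega)$. The difference of its pull-backs along the maps $(\Z/N\Z)^2\times V\to\Z/N\Z\times V$ given by $(i,j)\mapsto i+2j$ and $(i,j)\mapsto i$ is a cocycle. The commutator of this cocycle, evaluated on the standard basis, is
\[
t(1,2)-t(2,1)=dt(1,1,1)=\omega(m,m,m).
\]
By Lemma \ref{lem:local}, the new marking changes $\CS_\varphi(\omega)$ by $\iota\,\omega(m,m,m)$.
\end{proof}

\begin{theorem}\label{thm:six}
In the situation \eqref{eq:setup}, there is a surjective Scholz homomorphism $\varphi:\GG\to E$ that induces $\bar\varphi$, is marked at $T$ and at six further primes, and satisfies $\CS_\varphi=\lambda$.
\end{theorem}

\begin{proof}
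Enumerate $H_3(M)=\{a_1,\dots,a_k\}$. For $0\le i\le k$, let $H^{(i)}$ be the fibre product of $i$ copies of $H$ over $H^{(0)}=H/M$. It contains copies $M_1,\dots,M_i$ of $M$, which commute with each other. Let $\lambda_i\in\Omega(H^{(i)})^\vee$ be the image of $\lambda$ under the diagonal map. For $a\in H_3(M)$, write $[a]_j$ for the functional obtained by viewing $a$ in $H_3(M_j)$.

We construct surjective Scholz homomorphisms $\Phi_i:\GG\to H^{(i)}\rtimes\Gamma$, starting from $\Phi_0=\bar\varphi$, and elements $b_i\in H_3(M)$, such that
\[
\CS_{\Phi_i}=\lambda_i+[b_1]_1+\dots+[b_i]_i .
\]
Given $\Phi_{i-1}$, the functional $\lambda_i+\sum_{j<i}[b_j]_j$ on $\Omega(H^{(i)})$ has image $\CS_{\Phi_{i-1}}$. So Proposition \ref{prop:three}, applied to $M_i\subset H^{(i)}$, gives $\Phi_i$ and $b_i$, with a set $T_i$ of three new primes. For $q\in T_j$ with $j<i$, we choose the local lift of $x_q\in M_j$ to be the same element of $M_j\subset H^{(i)}$. Conjugation by $M_i$ does not change it. Hence $x_q\in M_j$ for $q\in T_j$ at every stage.

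Now form $H'=M_0\rtimes H^{(k)}$, where $M_0$ is one more copy of $M$. This $\Gamma$-group is isomorphic to a fibre product of $k+1$ copies of $H$, so its exponent divides $n$. By Lemma \ref{lem:cross}, choose $u_j\in W$ with
\begin{equation}\label{eq:prepared}
[a_j+b_j+\add_*u_j]\in J\qquad(1\le j\le k),
\end{equation}
and view $u_j$ in $H_3(M_0\times M_j)$. Let $\lambda'\in\Omega(H')^\vee$ be the sum of $\sum_j[u_j]$ and of the image of $\CS_{\Phi_k}$ under the inclusion $H^{(k)}\subset H'$. Since $u_j$ dies under projection to $M_j$, the image of $\lambda'$ in $\Omega(H^{(k)})^\vee$ is $\CS_{\Phi_k}$. We apply Proposition \ref{prop:three} once more, to $M_0\subset H'$, with the local lifts chosen as before. It gives a surjective Scholz homomorphism $\Phi'$, with a set $T'$ of three new primes, such that
\[
\CS_{\Phi'}=\lambda'+[a]_0\qquad\text{for some }a\in H_3(M).
\]

Let $j$ be the index with $a_j=a$. Compose $\Phi'$ with the surjective homomorphism
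\[
H'\to H,\qquad (x,(h_1,\dots,h_k))\mapsto xh_j,
\]
and call the result $\varphi$. This homomorphism is the addition on $M_0\times M_j$. For $i\ne j$ it kills $M_i$, and therefore also $[b_i]_i$ and $[u_i]$. It sends $\lambda_k$ to $\lambda$. Hence
\[
\CS_\varphi=\lambda+[b_j+\add_*u_j+a_j]\in\lambda+J
\]
by \eqref{eq:prepared}. At the primes of $T_i$ with $i\ne j$ we have $x_q=1$, so we can drop them. This leaves $T\cup T_j\cup T'$. Finally, Lemma \ref{lem:framing} at a prime of $T'$ gives $\CS_\varphi=\lambda$.
\end{proof}

\subsection{Conclusion}
Each $G/G_i$ is a $\Gamma$-group of exponent dividing $n$ on which $U$ acts trivially. For $G/G_l=1$, the map $\gamma$ is a surjective Scholz homomorphism marked at $S$, and its invariant is zero because $\Omega(1)=0$. We apply Theorem \ref{thm:six} with $H=G/G_{i-1}$, $M=G_i/G_{i-1}$ and $\lambda=0$, for $i=l,\dots,1$, skipping trivial factors. We obtain a surjective Scholz homomorphism $\GG\to G\rtimes\Gamma$ that is marked at $S$ and at no more than $6l$ other primes.

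Let $L'$ be the fixed field of the kernel of the induced surjection $\GG\to G\rtimes\Gal(L/K)$. For $v\in S$, the image of $\GG_v$ is conjugate to a subgroup of $\Gal(L/K)$, so it meets $G$ trivially. This is (1). Any other ramified prime $v$ is admissible, so it splits completely in $L$ and does not divide $n$. Its decomposition group and its inertia group both equal $\langle x_v\rangle$. This is (2), and Theorem \ref{thm:embedding} is proved. \qed

\section{Illustrations}\label{sec:illustrations}

\subsection{Groups of order $2^k$}
A group of order $2^k$ has chief length $k$. By Theorem \ref{thm:main}, it occurs over every number field with at most $6k$ ramified primes. Up to the constant, this is Serre's bound at the prime that the method of Scholz and Reichardt leaves out.

To compare with \cite{Schmid}, let $G$ have rank $d$ and $2$-class $c$. Each factor of the lower $2$-central series is generated by the squares of generators of the previous factor and by their commutators with the $d$ generators of $G$. So the $i$-th factor has rank at most $d(d+1)^{i-1}$, and $k\le(d+1)^c-1$. We thus obtain a bound of degree $c$ in the rank, valid over every number field.

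\subsection{Borel subgroups of Suzuki groups}
The bound can be much smaller than $\log|G|$. Let $q=2^{2h+1}\ge8$, and let $G$ be a Borel subgroup of the Suzuki group $\mathrm{Sz}(q)$, of order $q^2(q-1)$. Its normal Sylow $2$-subgroup $P$ has a cyclic complement of order $q-1$. This complement acts transitively on the non-zero elements of both $Z(P)$ and $P/Z(P)$, so these two groups of order $q$ are chief factors. If $q-1$ has $r$ prime factors, counted with multiplicity, then $\ell(G)=r+2$. Hence $G$ is a Galois group over every number field with at most $6r+12$ ramified primes. When $q-1$ is prime, $18$ primes suffice, however large $q$ is.

\end{document}
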